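\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\tr{\operatorname{tr}}
\def\wid{\operatorname{wd}}
\def\per{\mathrm{per}}
\def\Real{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The localisation length of random band matrices\\ up to the spectral edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the typical eigenvectors at the spectral edge of a Gaussian band
matrix of band width $W$ are exponentially localised on the scale $W^{6/5}$.
At relative distance $\kappa\gg W^{-4/5}$ from the edge they are localised on the
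scale $W^2\kappa$. If the size of the matrix satisfies $N\gg W^{6/5}\log N$, the
unfolded edge eigenvalues have Poisson statistics. We also find an exact
formula, valid for every $W$, which expresses the smallest Lyapunov exponent
through the density of states. The proofs use an isospectral flow that moves
one eigenvector along the band.
\end{abstract}

\section{Introduction}

This paper is about the eigenvectors of one-dimensional random band matrices,
mainly those near the ends of the spectrum. Let $\FF=\RR$ for $\beta=1$ and
$\FF=\CC$ for $\beta=2$. Let $H=(H_{uv})_{u,v\in\ZZ}$ be a Hermitian matrix
with independent entries on and above the diagonal, such that
\begin{equation}\label{eq:model}
H_{uu}\sim N(0,2/\beta),\qquad
H_{uv}\sim N_\FF(0,1)\ \ (0<|u-v|\le W),\qquad
H_{uv}=0\ \ (|u-v|>W).
\end{equation}
Denote by $H_N$ and $H_+$ its restrictions to $\{1,\dots,N\}$ and to
$\{1,2,\dots\}$. Denote by $H_N^{\per}$ the matrix defined by (\ref{eq:model})
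on $\ZZ/N\ZZ$, with the periodic distance $|\cdot|_N$. Set $q=2W+1$. For large
$W$, the eigenvalues follow the semicircle law on $[-2\sqrt q,2\sqrt q]$.

We recall what is known about the length of the eigenvectors. The works cited
treat several variants of (\ref{eq:model}).

\medskip\noindent{\bf (A)} In the bulk, Fyodorov and Mirlin \cite{FM} predicted
that this length is of order $W^2$. Schenker \cite{Sch} proved the upper bound
$W^8$, which was improved to $W^4$ in \cite{CS,CPSS} and to $W^2$ by Drogin
\cite{D}. The matching delocalisation results are due to Yau and Yin \cite{YaY}
and to Erd\H{o}s and Riabov \cite{ER}. Fan and Zou \cite{FZ} proved Poisson
statistics in the localised regime.

\medskip\noindent{\bf (B)} At the edge, the Thouless criterion and the work of
Silvestrov \cite{Si} predict the length $W^{6/5}$. Thus for $W\ll N^{5/6}$ one
expects localised eigenvectors and Poisson statistics. Sodin \cite{S} found the
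threshold $N^{5/6}$ in the behaviour of the eigenvalues. His matrices, which we
denote by $H^\flat_N$, are periodic, with zero diagonal and with random signs
($\beta=1$) or random phases ($\beta=2$) in the band. Set
\[ I(\lambda)=\Big(2\sqrt q\,\big(1-\tfrac{\lambda}{2W^{4/5}}\big),\,+\infty\Big). \]
By \cite[Theorem 1.2 and its proof]{S}, if $1\ll W\ll N^{5/6}$, then
\begin{equation}\label{eq:sodin}
\frac{W^{6/5}}{N}\,\EE\,\#\{\text{eigenvalues of $H_N^\flat$ in }I(\lambda)\}
\longrightarrow\sigma_\beta(\lambda)
\end{equation}
at the continuity points of a non-decreasing function $\sigma_\beta$. Liu and
Zou \cite{LZ} extended this analysis to the critical regime and to higher
dimensions.

Yang and Yin \cite{YY} proved that the eigenvectors at relative distance
$\kappa$ from the edge have length at least $\max(W^2\kappa,W^{6/5})$, up to
factors $N^\varepsilon$. They conjectured the matching upper bound, which
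places a mobility edge at $\kappa\asymp N/W^2$ when $N^{1/2}\ll W\ll N^{5/6}$.
The bound of \cite{D} is $W^2$ at all energies, and localisation on the scale
$W^{6/5}$ is listed as an open problem in \cite{FZ}.

\medskip\noindent{\bf (C)} The Thouless formula determines the \emph{sum} of the
positive Lyapunov exponents from the density of states. The localisation length
is the reciprocal of the \emph{smallest} one. For the multichannel
Schr\"odinger operator with white noise potential, the density of states was
recently computed by Fyodorov and Le Doussal \cite{FLD} and by Fyodorov
\cite{F}. Grabsch \cite{G} found the Lyapunov spectrum of the multichannel
equation, and related its smallest exponent to the density of states.
Theorem~\ref{th:exact} below is a relation of this kind for band matrices.

\medskip\noindent We turn to the results.

\medskip\noindent{\bf 1.} Call a unit vector $\psi$ \emph{$K$-localised} if there
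is a site $u_0$ such that
\begin{equation}\label{eq:loc}
\sum_{|u-u_0|>r}|\psi(u)|^2\le 2e^{-r/K}\qquad\text{for all }r\ge0 .
\end{equation}
Let $I_\kappa=\{E:|E|\ge2\sqrt q\,(1-\kappa)\}$. We write $E_i,\psi_i$ for the
ordered eigenvalues and the normalised eigenvectors of the matrix under
discussion.

\begin{thm}\label{th:loc}
For all $N>W\ge1$ and $K>0$, the eigenvectors of $H_N$ satisfy
\[ \EE\,\#\{i:\psi_i\text{ is not $K$-localised}\}\le\frac{\beta W(W+1)}{2K}\,N . \]
There is an absolute constant $C$ such that, for $CW^{-4/5}\le\kappa\le1/2$,
\[ \EE\,\#\{i:E_i\in I_\kappa,\ \psi_i\text{ is not $K$-localised}\}
\le \frac{CW^2\kappa}{K}\ \EE\,\#\{i:E_i\in I_\kappa\}. \]
\end{thm}

This is the upper bound conjectured in \cite{YY}, for the matrices $H_N$ and
for all but an arbitrarily small proportion of the eigenvectors. There is no
logarithmic loss. In particular, the typical edge eigenvectors are localised
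as soon as $W\ll N^{5/6}$.

\medskip\noindent{\bf 2.} Next we consider periodic matrices. Let $\rho=\rho_W$ be
the density of states measure, $\int f\,d\rho=\EE f(H)_{00}$. For $0<\eta<1$,
let $\wid_\eta(\psi)$ be the least number of consecutive sites that carry
$|\psi|^2$-mass at least $\eta$. Call $\lambda$ \emph{admissible} if
$\sigma_\beta$ is positive and continuous at $\lambda$.

\begin{thm}\label{th:P}
Let $W\to\infty$ and $N/(W^{6/5}\log N)\to\infty$, and let $\lambda$ be
admissible. The mean number of eigenvalues of $H_N^{\per}$ in $I(\lambda)$ is
$(\sigma_\beta(\lambda)+o(1))N/W^{6/5}$, and:
\begin{enumerate}
\item For every $0<\eta<1$,
\[ \lim_{A\to\infty}\limsup\frac{W^{6/5}}N\,\EE\,\#\Big\{i:E_i\in I(\lambda),\
\frac{\wid_\eta(\psi_i)}{W^{6/5}}\notin[A^{-1},A]\Big\}=0 . \]
\item Let $x_i=N\rho((E_i,\infty))$ be the unfolded eigenvalues, and let $U$ be
an independent uniform point of $[0,N\rho(I(\lambda))]$. Then
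$\sum_i\delta_{x_i-U}$ converges in distribution to the Poisson process of unit
intensity on $\RR$.
\end{enumerate}
\end{thm}

\noindent{\bf 3.} The equation $H\psi=E\psi$ is a recurrence of order $2W$. Let
$\gamma_W(E)$ be its smallest non-negative Lyapunov exponent, per site (see
Section~\ref{s:tm}). Define the \emph{boundary measure} $\nu=\nu_W$ by
\begin{equation}\label{eq:nu}
\int f\,d\nu=\frac\beta2\sum_{j=1}^W(W+1-j)\,\EE f(H_+)_{jj} .
\end{equation}
We also allow the band width to be any real $s>0$. Take $W=\lceil s\rceil$ in
(\ref{eq:model}), and give the outermost entries $H_{u,u+W}$ the density on
$\FF$ proportional to $|h|^{\beta(s-W)}e^{-\beta|h|^2/2}$. These entries tend to
zero as $s\downarrow W-1$. Let $\rho_s$ be the corresponding density of states
measure.

\begin{thm}\label{th:exact}
For every $W\ge1$,
\begin{equation}\label{eq:exact}
d\rho_W=2\gamma_W\,d\nu_W,\qquad
\nu_W=\frac\beta2\int_0^W\lceil s\rceil\,\rho_s\,ds .
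\end{equation}
In terms of densities, the localisation length is therefore
\[ \frac1{\gamma_W(E)}=\frac{\beta}{\rho_W(E)}\int_0^W\lceil s\rceil\,\rho_s(E)\,ds
\qquad\text{for almost every }E. \]
As $W\to\infty$, for admissible $\lambda$,
\begin{equation}\label{eq:profile}
\frac1{\rho_W(I(\lambda))}\int_{I(\lambda)}\frac{d\rho_W}{\gamma_W}
=(1+o(1))\,\beta\,W^{6/5}\,\frac{S_\beta(\lambda)}{\sigma_\beta(\lambda)},
\qquad S_\beta(\lambda)=\int_{-\infty}^\lambda\sigma_\beta(y)\,dy .
\end{equation}
\end{thm}

In other words, after averaging over windows, the localisation length at the
edge is $\beta W^{6/5}\sigma_\beta/\sigma_\beta'$.

\medskip\noindent{\bf 4.} For the matrices of \cite{S} we obtain a dynamical form of
localisation.

\begin{thm}\label{th:dyn}
Let $1\ll W\ll N^{5/6}$, and set
$\mathcal L=2W^{4/5}\big(1-H_N^\flat/(2\sqrt q)\big)$. Let $\varphi:\RR\to\CC$
be continuous, with $|\varphi|\le1$ and with compact support in
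$(-\infty,\lambda)$. Then, for every $A>0$,
\[ \limsup\ W^{6/5}\,\EE\sum_{|v|_N>AW^{6/5}}|\varphi(\mathcal L)_{0v}|^2
\le\frac{\pi\beta S_\beta(\lambda)}{A}. \]
\end{thm}

The same expression, summed over all $v$, tends to
$\int|\varphi|^2d\sigma_\beta$. The bound does not change when $\varphi(y)$ is
multiplied by $e^{ity}$. Hence, in the edge scaling limit, a wave packet stays
within distance $O(W^{6/5})$ of its origin, uniformly in time.

\medskip
The main tool is the Toda flow in its QR form \cite{Sy,DLNT}. It preserves the
spectrum and the band (see also \cite{AT}). For $W=1$, the law (\ref{eq:model})
is a thermal state of the Toda lattice. In that setting Spohn \cite{Sp}
obtained the density of states by differentiating in the pressure, and the
second identity in (\ref{eq:exact}) extends his formula. Aggarwal \cite{Ag}
used localisation to study the Toda dynamics. Here we use the dynamics to
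prove localisation.

One of the flows moves a chosen eigenvector along the band; for $W=1$ this is
the classical change of one norming constant, cf.\ \cite{GT}. The flow
preserves the Gaussian law, except when the eigenvector touches an end of the
interval. The mean length of the eigenvectors can therefore be read off from
their weight at the boundary, that is, from $\nu$. Deformations of the entries
are also the basis of \cite{Sch,CS,CPSS,D}; the one used here has no cost in
the interior.

Section~\ref{s:p} states the technical propositions. Those about the flow are
proved in Section~\ref{s:toda}. In Sections~\ref{s:maps} and~\ref{s:edge} we
estimate $\rho$ and $\nu$ near the edge by the moment method.
Section~\ref{s:tm} contains a lemma on transfer matrices.
Theorems~\ref{th:loc}--\ref{th:exact} are proved in Section~\ref{s:pr}, and
Theorem~\ref{th:dyn} in Section~\ref{s:signs}. Section~\ref{s:cr} lists what
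remains open.

\medskip\noindent{\bf Notation:} $C,c$ denote positive constants, which may differ
between occurrences and do not depend on $N,W$ unless indicated. $P_\Lambda$ is
the coordinate projection onto a set of sites $\Lambda$, and $P_u=P_{[1,u]}$.
A hat denotes division by $2\sqrt q$, as in $\widehat H=H/(2\sqrt q)$.

\section{Preliminaries}\label{s:p}

Cut into $W\times W$ blocks, $H$ is a block Jacobi matrix with i.i.d.\ blocks.
By Carleman's criterion, $H$ and $H_+$ are almost surely essentially
self-adjoint, so their finite restrictions converge to them in the strong
resolvent sense. Define $\nu^N$ by (\ref{eq:nu}) with $H_N$ in place of $H_+$.
As $N\to\infty$ with $W$ fixed, $\nu^N\to\nu$ and
$N^{-1}\EE\sum_i\delta_{E_i}\to\rho$ weakly.

We use three standard facts; see \cite{AW,CGK}. Let $G(E)=(E-H_N)^{-1}$, and
let $\zeta$ be a unit vector over $\FF$ supported on $W$ consecutive sites.
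Then $x=\langle\zeta,H\zeta\rangle$ has a Gaussian density $p\le1$ and is
independent of $H-x\zeta\zeta^*$. Let $x_E$ be the value of $x$ that makes $E$
an eigenvalue. \emph{Spectral averaging} states that
\begin{equation}\label{eq:av}
\EE\sum_i|\langle\zeta,\psi_i\rangle|^2F(E_i,\psi_i)
=\int\EE\big[p(x_E)\,F(E,G(E)\zeta)\big]\,dE
\end{equation}
for every $F\ge0$ that depends on its second argument only through the line it
spans. \emph{Wegner's estimate}, applied to a Schur complement, gives
\begin{equation}\label{eq:weg}
\PP\{\|P_\Lambda G(E)P_\Lambda\|>t\}\le C\,\#\Lambda/t ,
\end{equation}
also for principal submatrices of $H_N$. \emph{Minami's estimate} states that
$H_N$ or $H^{\per}_N$ has two or more eigenvalues in an interval $J$ with
probability at most $C(N|J|)^2$.

By (\ref{eq:av}), the density of $\rho$ (and likewise of $\rho_s$) is at most
$1$, and the densities of $\nu^N$ and $\nu$ are at most $C_W$. For
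$\zeta=\delta_u$, the Schur formula and (\ref{eq:weg}) show that $x_E$ is tight,
uniformly in $u,N$ and locally uniformly in $E$. Hence the density of $\rho$ is
positive almost everywhere.

Almost surely $\delta_1$ and $\delta_N$ are cyclic for $H_N$, since cyclicity is
the non-vanishing of a polynomial and holds for Jacobi matrices. So the
spectrum is simple and $\psi_i(1)\psi_i(N)\ne0$. For an eigenvector $\psi$, set
\[ m_u=\|P_u\psi\|^2,\qquad \theta_u=\log\frac{m_u}{1-m_u}\quad(1\le u<N),\qquad
\theta(\psi)=(\theta_1\le\dots\le\theta_{N-1}). \]
Its weights at the two ends are the following functions of $\theta$:
\[ w=\frac\beta2\sum_{k=1}^Wm_k,\qquad w'=\frac\beta2\sum_{k=1}^W(1-m_{N-k}). \]
Writing $w_i=w(\theta(\psi_i))$, we have $\nu^N(I)=\EE\sum_{E_i\in I}w_i$. Let
$\theta+t$ denote the shift of all the coordinates by $t$.

\begin{prop}\label{p:shift}
Let $N>W$, $1\le i\le N$, $t\in\RR$, and $\theta=\theta(\psi_i)$. For every
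measurable $F\ge0$,
\[ \EE F(E_i,\theta)=\EE\Big[F(E_i,\theta+t)\,
\exp\Big\{-\int_0^t(w-w')(\theta+r)\,dr\Big\}\Big]. \]
\end{prop}

\begin{cor}\label{c:key}
For every Borel set $I$ and every measurable $b\ge0$,
\[ \EE\sum_{E_i\in I}b(\theta(\psi_i))\le\nu^N(I)\,\sup_\theta\int_\RR b(\theta+t)\,dt . \]
\end{cor}

\begin{proof}
Apply the proposition to $F=\mathbf 1_I(E)\,w(\theta)\,b(\theta-t)$, drop
$w'\ge0$, and integrate over $t>0$:
\[ \EE\Big[\mathbf 1_I\,w(\theta)\int_0^\infty b(\theta-t)\,dt\Big]\ge
\EE\Big[\mathbf 1_I\,b(\theta)\int_0^\infty w(\theta+t)\,
e^{-\int_0^tw(\theta+r)dr}\,dt\Big]. \]
The last integral equals $1$, because $w(\theta+t)$ is positive and increasing
in $t$. Sum over $i$.
\end{proof}

The next statement is a substitute for Minami's estimate which loses no powers
of $W$.

\begin{prop}\label{p:pair}
Fix $W$, an interval $J$, and $T\ge2$. Let $Z_u$ be the number of eigenvectors
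of $H_N$ with $E_i\in J$ and $e^{-T}\le m_u\le1/4$. Then
\[ \limsup_{N\to\infty}\ \max_u\ \EE Z_u(Z_u-1)\le T^2\nu(J)^2 . \]
\end{prop}

Finally, here is the information that we need about the edge.

\begin{prop}\label{p:edge}\hfill
\begin{enumerate}
\item If $CW^{-4/5}\le\kappa\le1/2$, then $\nu^N(I_\kappa)\le CW^2\kappa^{5/2}$.
If also $N\ge W^2\kappa$, the mean number of eigenvalues of $H_N$ in $I_\kappa$
is at least $cN\kappa^{3/2}$.
\item As $W\to\infty$, $\nu(I(\lambda))\to\frac\beta2S_\beta(\lambda)$. At the
continuity points of $\sigma_\beta$, we have
$W^{6/5}\rho(I(\lambda))\to\sigma_\beta(\lambda)$, and (\ref{eq:sodin}) holds
for $H_N^{\per}$.
\item For fixed $\lambda$ and $\eta$,
\[ \lim_{\delta\to0}\limsup_{W\to\infty}\frac{W^{6/5}}N\,
\EE\,\#\{i:E_i\in I(\lambda),\ \wid_\eta(\psi_i)\le\delta W^{6/5}\}=0 . \]
This holds for $H_N$ uniformly in $N$, and for $H^{\per}_N$ if $N\gg W^{6/5}$.
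\end{enumerate}
\end{prop}

\section{The Toda flow}\label{s:toda}

In this section $H$ denotes a point of the real vector space $\mathcal B$ of
Hermitian $N\times N$ matrices over $\FF$ that vanish for $|u-v|>W$, where
$N>W$. For band width $s\in(W-1,W]$, put $a=\beta(s-W)/2$. The law of $H_N$ has
density proportional to
\begin{equation}\label{eq:dens}
\exp\Big\{-\frac\beta4\tr H^2\Big\}\prod_{u=1}^{N-W}|H_{u+W,u}|^{2a}.
\end{equation}

For a smooth function $g>0$, write $g(H)=R^*R$, where $R$ is upper triangular
with positive diagonal, and set
\[ H^g=RHR^{-1}=(R^*)^{-1}HR^* . \]
The two expressions agree since $R^*R$ commutes with $H$. So $H^g$ is
Hermitian. The first expression shows that it vanishes below the band, hence
$H^g\in\mathcal B$. It has the same spectrum as $H$.

Let $D_u(g;H)$ be the leading $u\times u$ minor of $g(H)$. The identity
$\tilde g(H^g)=(R^*)^{-1}(g\tilde g)(H)R^{-1}$ implies
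\begin{equation}\label{eq:coc}
(H^g)^{\tilde g}=H^{g\tilde g},\qquad
D_u(\tilde g;H^g)=\frac{D_u(g\tilde g;H)}{D_u(g;H)} .
\end{equation}
Thus $H(t)=H^{\exp(tf)}$ is a flow on $\mathcal B$, for every smooth real $f$.
Set
\[ c_j=\frac\beta2(W+1-j)+a,\qquad L_f=\sum_{j=1}^Wc_jf(H)_{jj},\qquad
L'_f=\sum_{j=1}^Wc_jf(H)_{N+1-j,N+1-j}. \]

\begin{lemma}\label{l:liou}
Under (\ref{eq:dens}), for every measurable $\Phi\ge0$,
\[ \EE\Phi(H)=\EE\Big[\Phi(H(t))\exp\Big\{-\int_0^t(L_f-L'_f)(H(r))\,dr\Big\}\Big]. \]
\end{lemma}

\begin{proof}
Write $f(H)=\Pi+\Pi^*$, with $\Pi$ upper triangular with real diagonal, and
abbreviate $f_u=f(H)_{uu}=2\Pi_{uu}$. Differentiating $R^*R=e^{tf(H)}$ at $t=0$
gives $\dot R=\Pi$. So the flow is generated by the vector field
$\dot H=[\Pi,H]$. We compute its divergence.

Let $\{U_\alpha\}$ be the standard real basis of the upper triangular matrices
that are supported in the band and have real diagonal. Then
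$x_\alpha=\Real\tr(U_\alpha H)$ are linear coordinates on $\mathcal B$. Let
$V=\frac12\tr F(H)$, where $F'=f$. Since $dV=\Real\tr(\Pi\,dH)$, the part of
$\Pi$ inside the band is $\sum_\alpha(\partial_\alpha V)U_\alpha$. The
commutator of $U_\alpha$ with the rest of $\Pi$ is supported above the band, and
pairs to zero with $H$. Therefore
\[ \dot x_\alpha=\Real\tr([U_\alpha,\Pi]H)
=\sum_{\alpha'}\omega_{\alpha\alpha'}\,\partial_{\alpha'}V,
\qquad\omega_{\alpha\alpha'}=\Real\tr([U_\alpha,U_{\alpha'}]H). \]
As $\omega$ is antisymmetric, the second derivatives of $V$ cancel in
$\sum_\alpha\partial_\alpha\dot x_\alpha$. What remains is the sum over $\alpha$
of the coefficient of $U_\alpha$ in $[U_\alpha,\Pi]$. For $U_\alpha$ at position
$(u,v)$ this coefficient is $\Pi_{vv}-\Pi_{uu}$. The divergence is thus
\[ \frac\beta2\sum_{0<v-u\le W}(f_v-f_u)
=\frac\beta2\sum_{j=1}^W(W+1-j)(f_{N+1-j}-f_j). \]
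Next, $\tr H^2$ is conserved, and
\begin{equation}\label{eq:outer}
\frac d{dt}\log|H_{u+W,u}|^2=f_{u+W}-f_u .
\end{equation}
So the logarithm of (\ref{eq:dens}) changes at the rate
$a\sum_{j\le W}(f_{N+1-j}-f_j)$. The two contributions add up to $L'_f-L_f$, and
the lemma follows from Liouville's formula.
\end{proof}

In the next two proofs $a=0$. Near a given simple spectrum, the projection
$\psi_i\psi_i^*$ equals $f(H)$ for one smooth $f$. The flows preserve the
spectrum, so we may split the space of simple spectra into countably many
pieces and apply Lemma~\ref{l:liou} on each. Hence the lemma holds when $f(H)$
is a fixed linear combination of the projections $\psi_i\psi_i^*$.

\begin{proof}[Proof of Proposition~\ref{p:shift}]
Take $f(H)=\psi_i\psi_i^*$. Then $L_f=w$, $L_f'=w'$, and
$D_u(e^{tf};H)=(1-m_u)+m_ue^t$. By (\ref{eq:coc}), the flow for time $t$
multiplies the ratio $m_u/(1-m_u)$ of the two coefficients by $e^t$. That is, it
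replaces $\theta$ with $\theta+t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pair}]
Fix $i\ne j$. Let $H(t,t')=H^g$, where
$g(H)=\exp(t\psi_i\psi_i^*+t'\psi_j\psi_j^*)$. Let $Q$ be the Gram matrix of
$P_u\psi_i,P_u\psi_j$. Then
\begin{equation}\label{eq:two}
D_u(g;H)=d_0+d_1e^t+d_2e^{t'}+e^{t+t'}\det Q,\qquad
d_0=\det(1-Q),\quad d_l=Q_{ll}-\det Q .
\end{equation}
By (\ref{eq:coc}), the flow multiplies $d_1/d_0$ by $e^t$ and $d_2/d_0$ by
$e^{t'}$. Let $b$ be the indicator that both $\psi_i$ and $\psi_j$ are counted in
$Z_u$. If $b=1$, then $\frac12\le d_0\le1$ and $\frac34Q_{ll}\le d_l\le Q_{ll}$,
so both ratios lie in $[\frac34e^{-T},\frac12]$. Consequently
\[ \iint_{\RR^2}b(H(t,t'))\,dt\,dt'\le T^2\chi,\qquad
\chi=\mathbf 1\{E_i,E_j\in J\}. \]

Put $\mathcal J(t,t')=\prod_{k\le W}D_k(g;H)^{-\beta/2}$. By (\ref{eq:coc}), the
partial derivatives of $\log\mathcal J$ are $-w_i$ and $-w_j$, evaluated at
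$H(t,t')$. So for $t,t'\ge0$ the exponential factor in Lemma~\ref{l:liou} is at
least $\mathcal J(t,t')$. Moreover,
\[ \partial_t\partial_{t'}\mathcal J=w_{ij}(H(t,t'))\,\mathcal J,\qquad
w_{ij}=w_iw_j-\partial_{t'}w_i . \]
Here $w_{ij}\ge0$, since (\ref{eq:two}) gives $\partial_{t'}Q_{11}=-|Q_{12}|^2$
for every $u$. The integral of $\partial_t\partial_{t'}\mathcal J$ over the
positive quadrant is $1$, because $\mathcal J(0,0)=1$ and $\mathcal J\to0$ as
$\max(t,t')\to\infty$. Arguing as in Corollary~\ref{c:key},
\[ \EE b\le\EE\Big[w_{ij}\iint_{t,t'>0}b(H(-t,-t'))\,dt\,dt'\Big]
\le T^2\,\EE[\chi w_{ij}]. \]
Differentiate Lemma~\ref{l:liou} at time zero, with $f(H)=\psi_j\psi_j^*$ and
$\Phi=\chi w_i$. This gives $\EE[\chi w_{ij}]=\EE[\chi w_iw'_j]$. Summing over
$i\neq j$, we get
\[ \EE Z_u(Z_u-1)\le T^2\,\EE[L_fL'_f] \]
for any bounded continuous $f\ge\mathbf 1_J$.

By strong resolvent convergence, $L_f$ and $L'_f$ change by $o(1)$ in $L^2$ if
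they are computed from the left and the right half of the matrix,
respectively. The halves are independent, so $\EE[L_fL'_f]\to(\int f\,d\nu)^2$.
Take the infimum over $f$.
\end{proof}

\begin{lemma}\label{l:width}
The second identity in (\ref{eq:exact}) holds.
\end{lemma}

\begin{proof}
Let $f$ be a polynomial. For large $N$, the variable $L_f$ depends only on the
entries in a fixed corner of the matrix. Denote its expectation by
$\nu_s(f)$; for integer $s$ this agrees with (\ref{eq:nu}).

Let $Y=\sum_{u\le M}\log|H_{u+W,u}|^2$, where $M$ is large and $N$ is much larger.
By (\ref{eq:dens}),
\[ \partial_a\nu_s(f)=\sum_{j\le W}\EE f_j+\operatorname{Cov}(L_f,Y). \]
Differentiate Lemma~\ref{l:liou} at $t=0$ with $\Phi=Y$. To justify this, first
multiply $\Phi$ by a cutoff in the conserved quantity $\tr H^2$. We get
$\EE\dot Y=\EE[(L_f-L_f')Y]$. The variable $L'_f$ is independent of $Y$ and has
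the same mean as $L_f$. Hence, by (\ref{eq:outer}),
\[ \operatorname{Cov}(L_f,Y)=\EE\dot Y=W\int f\,d\rho_s-\sum_{j\le W}\EE f_j . \]
Thus $\partial_s\nu_s(f)=\frac\beta2\lceil s\rceil\int f\,d\rho_s$ for
non-integer $s$.

As $s\downarrow W-1$, the coefficient $c_W$ and the moments of the outermost
entries tend to zero. So $\nu_s(f)$ is continuous in $s$, and tends to zero as
$s\downarrow0$. Integrating in $s$, we see that the two measures have the same
moments. Their $2n$-th moments are at most $(C_Wn)^n$, so the measures coincide.
\end{proof}

\section{Labelled maps}\label{s:maps}

Let $\mu(n)=\EE(\widehat H^{2n})_{00}$, and define $\mu^{\per}(n)$ and
$\mu^\flat(n)$ in the same way for $H_N^{\per}$ and $H_N^\flat$.

\begin{lemma}\label{l:mom}\hfill
\begin{enumerate}
\item $\mu(n)\le C_Rn^{-3/2}$ for $1\le n\le RW^{4/5}$.
\item $\EE\tr\widehat H_N^{2n}\ge cNn^{-3/2}$ if $N\ge CWn^{1/4}$.
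\end{enumerate}
Now let $W\to\infty$, $n\asymp W^{4/5}$ and $N\gg W^{6/5}$. Then:
\begin{enumerate}
\item[3.] $\mu^{\per}(n)-\mu(n)$ and $\mu^{\per}(n)-\mu^\flat(n)$ are
$o(n^{-3/2})$.
\item[4.] $\lim_{\delta\to0}\limsup\,n^{3/2}\sum_{|v|\le\delta W^{6/5}}
\EE|(\widehat H^n)_{0v}|^2=0$, and the same holds for $H_N^{\per}$.
\end{enumerate}
\end{lemma}

The proof uses the reduction to diagrams of \cite{FS,S}. The same reduction is
used for labelled maps in \cite{CMS}.

\begin{proof}
By Wick's formula, $\EE(H^{2n})_{00}$ counts labelled gluings of a rooted
$2n$-gon. A gluing identifies the sides in pairs, orientably if $\beta=2$, and
produces a map with one face and $n$ edges. A labelling assigns a site to each
vertex, with $0$ at the root, so that the labels of adjacent vertices are at
distance at most $W$. Let $h\le n$ be the number of independent cycles of the
map.

Delete the leaves other than the root vertex, repeatedly. Each deletion divides
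the number of labellings by $q$. We are left with a \emph{reduced map}, with $k$
edges, say. The deleted part is a sequence of $2k+1$ plane trees. It is coded
by a $\pm1$ path of length $2n$ from $0$ to $-2k$ that does not go below $-2k$.
The number of such paths is
\begin{equation}\label{eq:F}
F(n,k)=\frac{2k+1}{n+k+1}\binom{2n}{n-k}\le C\,4^n(k+1)\,n^{-3/2}e^{-ck^2/n}.
\end{equation}
If $h=0$, then $k=0$, and the contribution to $\mu(n)$ is
$4^{-n}F(n,0)\asymp n^{-3/2}$.

If $h\ge1$, erase the non-root vertices of degree two. This leaves a
\emph{diagram} with $e$ edges, which stand for chains of lengths
$k_1+\dots+k_e=k$. Its non-root vertices have degree at least three, so
$h\le e\le3h-1$. A diagram is determined by a plane spanning tree, the positions
of the other $2h$ half-edges, their pairing, and their twists. So there are at
most $(Ch)^h$ diagrams.

\smallskip\noindent\emph{Part 1.} The walk with steps uniform in
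$\{-W,\dots,W\}$ has $k$-step probabilities at most $C/(W\sqrt k)$. They are
unimodal, so on $\ZZ/N\ZZ$ the bound is $C/(W\sqrt k)+C/N$. Apply this to the
$h$ chains outside a spanning tree of the diagram. The number of labellings of
the reduced map, divided by $q^k$, is at most
\begin{equation}\label{eq:lab}
\Big(\frac CW\Big)^h\Big(1+\frac{W\sqrt k}N\Big)^h
\prod_{l\notin\text{tree}}k_l^{-1/2},
\end{equation}
where $N=\infty$ corresponds to $\ZZ$.

Put $d=e-h/2$, so that $h/2\le d\le5h/2-1$. The sum of the last product over
$k_1+\dots+k_e=k$ is at most $C^hk^{d-1}/\Gamma(d)$. Sum over $k$, using
(\ref{eq:F}) and $\sum_kk^de^{-ck^2/n}\le C^{d+1}n^{(d+1)/2}d^{d/2}$. Then use
$(n/h)^{(d+1)/2}\le(n/h)^{5h/4}$. The maps with $h$ cycles contribute to
$\mu(n)$ or $\mu^{\per}(n)$ at most
\begin{equation}\label{eq:h}
n^{-3/2}\Big[\frac{Cn^{5/4}}W\Big(h^{-1/4}+\frac{Wn^{1/4}}N\Big)\Big]^h .
\end{equation}
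Summing over $h$ with $N=\infty$ proves Part 1.

\smallskip\noindent\emph{Part 2.} Keep only the trees. For a uniform plane tree
with $n$ edges and label increments uniform in $\{-1,0,1\}$, the largest
absolute label has mean $O(n^{1/4})$ \cite{ChS}. By the contraction principle
for symmetric random variables, the mean is $O(Wn^{1/4})$ for our increments.
So if the root is placed in the middle half of $[1,N]$, at least half of the
$q^nF(n,0)$ labelled trees stay inside $[1,N]$.

\smallskip\noindent\emph{Truncation.} In Parts 3 and 4 we may keep only the terms
with $h\le h_0$ and, if $h\geq 1$, with $\sqrt n/A\le k_l\le A\sqrt n$ for all
$l$. The error is an arbitrarily small multiple of $n^{-3/2}$ when $h_0$ and $A$
are large. For $h_0$ this follows from (\ref{eq:h}). For $A$ it holds because,
in the variables $k_l/\sqrt n$, the bounds (\ref{eq:F}) and (\ref{eq:lab}) give a
Riemann sum of a convergent integral. In the remaining terms, (\ref{eq:lab}) is
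of order $(Wn^{1/4})^{-h}$, and these bounds add up to $O(n^{-3/2})$.

\smallskip\noindent\emph{Part 3.} Consider the labellings of a reduced map by
$\ZZ/N\ZZ$. If a labelling is not injective, some two vertices have the same
label. If it does not lift to $\ZZ$, the increments along some half of some
chain add up to at least $N/(2e)$ in absolute value.

Fix the two vertices, or the half-chain. In each chain outside the spanning
tree, choose a segment of length at least $k_l/4$ whose interior avoids them.
These segments give the factor $O((Wn^{1/4})^{-h})$. Removing them leaves a
tree, on which the increments are independent. There the first event has
probability at most $1/q$, and the second has probability $O(W^2\sqrt n/N^2)$.
Since $k^2/q\to0$ and $W^2\sqrt n/N^2\to0$, both kinds of labellings contribute
$o(n^{-3/2})$.

The labellings that lift give exactly $\mu(n)$. This proves the first claim.

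For the second, note that $\mu^\flat\le\mu^{\per}$, since every mixed moment of
the entries of $H^\flat_N$ lies between $0$ and the Gaussian one. The non-zero
entries of $H_N^\flat$ have modulus one, so backtracking steps cancel. Hence
$(H^\flat_N)^{2n}=\sum_kF'(n,k)H^{(2k)}$, where $H^{(2k)}$ is the sum over
non-backtracking paths of length $2k$. The coefficient $F'(n,k)$ counts the
walks of length $2n$ between two vertices at distance $2k$ in the $2W$-regular
tree, so
\[ F'(n,k)\ge(2W-1)^{n-k}F(n,k)=(1-o(1))\,q^{n-k}F(n,k). \]
After truncation, the reduced maps are simple graphs. The contour of an
injectively labelled one is a non-backtracking path. This path determines the
map, and contributes $1$ to $\EE H^{(2k)}_{00}$. Thus
$\mu^\flat(n)\ge\mu^{\per}(n)-o(n^{-3/2})$.

\smallskip\noindent\emph{Part 4.} The sum counts the labelled gluings in which the
$n$-th corner of the polygon has label within $\delta W^{6/5}$ of $0$. Let $j$ be
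the height of this corner in its tree. It equals the value of the coding path
at time $n$ minus its running minimum.

There are at most $C4^n(k+1)(j_0+1)n^{-2}$ coding paths with $j\le j_0$. Indeed,
for a simple random walk, the constraints on the first and on the second
quarter of the path have probabilities at most $C(k+1)/\sqrt n$ and
$C(j_0+1)/\sqrt n$. By the ballot theorem, at most $C2^n/n$ second halves are
possible. Comparing with (\ref{eq:F}), the terms with $j\le\delta\sqrt n$
contribute $O(\delta n^{-3/2})$.

If $j>\delta\sqrt n$, condition on the labels of the reduced map. The $j$
independent increments bring the label into the given range with probability
at most $C\delta W^{6/5}\big((W\sqrt j)^{-1}+N^{-1}\big)=O(\sqrt\delta)$.
\end{proof}

\section{Proof of Proposition~\ref{p:edge}}\label{s:edge}

All the mixed moments of the entries are non-negative and non-decreasing in
$s$. So $M_s(n)=\int E^{2n}d\rho_s$ is non-decreasing in $s$, and
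Lemma~\ref{l:width} gives
\begin{equation}\label{eq:sand}
\frac\beta2\sum_{k=2}^Wk\,M_{k-1}(n)\le\int E^{2n}d\nu
\le\frac\beta2\sum_{k=1}^Wk\,M_k(n).
\end{equation}
Let $W\ge2$ and $n\le RW^{4/5}$. For $k\ge W/2$, Lemma~\ref{l:mom} yields
$M_k(n)\le C_Rn^{-3/2}(8k+4)^n$. Also,
$\sum_{k\le W}((2k+1)/q)^n\le C_RW/n$, and this sum is asymptotic to $W/n$ if
$n\to\infty$. By monotonicity, the terms with $k<W/2$ in (\ref{eq:sand}) add up
to at most $C_RW^2n^{-3/2}(5/7)^n(4q)^n$. The even moments of $\nu^N$ are at most
those of $\nu$, again by positivity. Therefore
\begin{equation}\label{eq:numom}
\int\widehat E^{2n}d\nu^N\le\int\widehat E^{2n}d\nu\le C_RW^2n^{-5/2}.
\end{equation}

\medskip\noindent\emph{Part 1.} The bound on $\nu^N(I_\kappa)$ follows from
(\ref{eq:numom}) with $n=\lceil1/\kappa\rceil$.

Next, put $\tau(n)=\EE\tr\widehat H_N^{2n}\le N\mu(n)$, and take
$n=\lceil A/\kappa\rceil$, with $A$ a large absolute constant. If the constant in
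the assumption $\kappa\ge CW^{-4/5}$ is large enough, then $4n\le W^{4/5}$, and
$N\ge W^2\kappa$ ensures that Part 2 of Lemma~\ref{l:mom} applies. So
$\tau(n)$, $\tau(2n)$ and $\tau(4n)$ are all of order $Nn^{-3/2}$, with constants
independent of $A$. The eigenvalues outside $I_\kappa$ contribute at most
$e^{-2A}\tau(n)\le\tau(2n)/2$ to $\tau(2n)$. By the Cauchy--Schwarz inequality,
\[ \EE\,\#\{i:E_i\in I_\kappa\}\ge\frac{\tau(2n)^2}{4\tau(4n)}\ge cN\kappa^{3/2}. \]

\medskip\noindent\emph{Part 2.} All our mean measures are symmetric. For $E>0$, the
variable $y=-2W^{4/5}\log\widehat E$ agrees with the parameter $\lambda$ up to
$o(1)$ on compact sets, and $\widehat E^{2n}=e^{-ty}$ for $t=n/W^{4/5}$. So the
moments are Laplace transforms.

By Lemma~\ref{l:mom}, $W^{6/5}\mu^\flat(n)$ stays bounded whenever
$n/W^{4/5}\to t\in(0,\infty)$. As $t$ is arbitrary, this gives uniform
integrability, and (\ref{eq:sodin}) implies
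\[ W^{6/5}\mu^\flat(n)\longrightarrow2\int e^{-ty}d\sigma_\beta(y)<\infty . \]
By Part 3 of that lemma, the same holds for $\mu$ and $\mu^{\per}$. The sums in
(\ref{eq:sand}) are dominated by $k=(1-o(1))W$, hence
\[ \int\widehat E^{2n}d\nu=(1+o(1))\,\frac{\beta W^2}{2n}\,\mu(n)
\longrightarrow\frac\beta t\int e^{-ty}d\sigma_\beta(y)
=2\int e^{-ty}\,\frac\beta2\sigma_\beta(y)\,dy . \]
Now apply the continuity theorem for Laplace transforms.

\medskip\noindent\emph{Part 3.} Let $n=\lfloor W^{4/5}\rfloor$, so that
$\widehat E^{2n}\ge c_\lambda$ on $I(\lambda)$. For any set of sites $\Lambda$,
\[ \|P_\Lambda\widehat H_N^{2n}P_\Lambda\|_{HS}^2
=\sum_{i,j}\widehat E_i^{2n}\widehat E_j^{2n}|\langle\psi_i,P_\Lambda\psi_j\rangle|^2
\ge c_\lambda^2\sum_{E_i\in I(\lambda)}\|P_\Lambda\psi_i\|^4 . \]
Sum over a family of intervals of length at most $3\delta W^{6/5}$, with bounded
overlap, such that every interval of length $\delta W^{6/5}$ lies in one of
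them. The mean number of eigenvectors in question is then at most
\[ C_{\lambda}\,\eta^{-2}N\sum_{|v|\le3\delta W^{6/5}}\EE|(\widehat H^{2n})_{0v}|^2 , \]
where we replaced $H_N$ with $H$ by positivity. Apply Part 4 of
Lemma~\ref{l:mom}. The periodic case is the same. \qed

\section{Transfer matrices}\label{s:tm}

In this section $W$ is a fixed integer, $E$ lies in a bounded interval, and the
constants depend on both. Let $A_x$ and $B_x$ be the blocks of $H$ at positions
$(x,x)$ and $(x,x+1)$. The blocks $B_x$ are triangular and almost surely
invertible. If $H\psi=E\psi$, and $\psi_x$ denotes the $x$-th block of $\psi$,
then the matrix
\[ T_x=\begin{pmatrix}E-A_x&-1\\1&0\end{pmatrix}
\begin{pmatrix}B_{x-1}^{-1}&0\\0&B_{x-1}^*\end{pmatrix} \]
maps $(B_{x-1}\psi_x,\psi_{x-1})$ to $(B_x\psi_{x+1},\psi_x)$. The $T_x$ are
i.i.d., and $\EE\log\|T_x\|\le C$. Both factors preserve the form
$\Omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. So the
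singular values of a product are $s_1\ge\dots\ge s_W\ge1$ and their
reciprocals. By definition,
\[ \gamma_W(E)=\lim_{n\to\infty}\frac1{nW}\log s_W(T_n\cdots T_1). \]
The limit exists in $L^1$, by the subadditive ergodic theorem applied to
exterior powers.

\begin{lemma}\label{l:green}
Let $N=nW$, and let $G_{xy}$ be the blocks of $G(E)$. Let $\zeta$ be an
independent uniform unit vector in $\FF^W$. Then
\[ \EE\Big|\frac1N\log\frac{\|G_{11}\zeta\|}{\|G_{n1}\zeta\|}-\gamma_W(E)\Big| \]
is bounded uniformly in $n\ge3$ and $E$, and tends to zero as $n\to\infty$.
\end{lemma}

\begin{proof}
For any fixed matrix $X\ne0$, $\EE\big|\log\|X\zeta\|-\log\|X\|\big|\le C$. By
(\ref{eq:weg}), and by the Schur formula for $G_{11}^{-1}$ together with
(\ref{eq:weg}), $\EE\big|\log\|G_{11}\|\big|\le C$. It remains to treat
$\|G_{n1}\|=\|G_{1n}\|$.

Solving the recurrence from the left end gives $G_{1n}=X^{-1}$, where
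\[ X=\begin{pmatrix}E-A_n&-1\end{pmatrix}\mathcal T
\begin{pmatrix}E-A_1\\1\end{pmatrix},\qquad
\mathcal T=\begin{pmatrix}B_{n-1}^{-1}&0\\0&B_{n-1}^*\end{pmatrix}T_{n-1}\cdots T_2 . \]
Condition on $\mathcal T$, which is independent of $A_1,A_n$. Write its Cartan
decomposition as $\mathcal T=K_1\operatorname{diag}(\Delta,\Delta^{-1})K_2$. Here
$\Delta=\operatorname{diag}(s_1,\dots,s_W)$, and $K_1,K_2$ are unitary and commute
with $\Omega$.

The exterior power $\wedge^kX$ is a polynomial of bounded degree in the real
coordinates of $A_1,A_n$. Its coefficients are at most $Cs_1\cdots s_k$. For a
lower bound, evaluate it at the complex point $E-A_1=E-A_n=i\cdot1$. The two
outer factors of $X$ then span left and right eigenspaces of $\Omega$, which
$K_1$ and $K_2$ preserve. So at this point $X=-(\Delta+\Delta^{-1})$ up to
unitary factors, and $\|\wedge^kX\|\ge s_1\cdots s_k$.

Hence the norm of this polynomial is of order $s_1\cdots s_k$. The small ball
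estimate for polynomials of bounded degree in Gaussian variables \cite{CW}
gives
\[ \EE\big|\log\|\wedge^kX\|-\log(s_1\cdots s_k)\big|\le C . \]
Since $\|X^{-1}\|=\|\wedge^{W-1}X\|/\|\wedge^WX\|$, we obtain
$\EE\big|\log\|G_{1n}\|+\log s_W(\mathcal T)\big|\le C$. The lemma follows.
\end{proof}

\section{Proof of the main results}\label{s:pr}

\begin{proof}[Proof of Theorem~\ref{th:loc}]
Let $b(\theta)=1$ if some interval $J\ni0$ contains more than $K|J|$ of the
points $\theta_u$, and let $b(\theta)=0$ otherwise. The Hardy--Littlewood weak
type inequality for the measure $\sum_u\delta_{\theta_u}$ gives
$\int b(\theta+t)\,dt\le2N/K$.

Let $u_0=\min\{u:m_u\ge1/2\}$ be the \emph{median} of $\psi$. If $b(\theta)=0$,
then $\theta_{u_0+k}\ge(k+1)/K$ and $\theta_{u_0-k-1}\le-(k+1)/K$ for $k\ge0$.
Since $1-m_u\le e^{-\theta_u}$ and $m_u\le e^{\theta_u}$, the bound
(\ref{eq:loc}) holds with this $u_0$. By Corollary~\ref{c:key},
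\begin{equation}\label{eq:main}
\EE\,\#\{i:E_i\in I,\ \psi_i\text{ is not $K$-localised about its median}\}
\le\frac{2N}K\,\nu^N(I).
\end{equation}
The first claim follows, as $\nu^N(\RR)=\beta W(W+1)/4$. For $N\ge W^2\kappa$,
the second follows from Part 1 of Proposition~\ref{p:edge}. For $N<W^2\kappa$
it is trivial: either $K\le CW^2\kappa$, or $K>2N$ and every unit vector is
$K$-localised.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:P}]
The mean number of eigenvalues and the lower bound on the width are contained
in Proposition~\ref{p:edge}. For the rest we split the matrix into independent
boxes, as in \cite{Mi}. The averaging over the unfolded energy is as in
\cite{Kl}.

Put $I=I(\lambda)$ and $\xi=W^{6/5}$, so that $\rho(I)\asymp1/\xi$ and
$\nu(I)=O(1)$. Set
\[ K=\omega\xi,\qquad\ell=\lceil\omega^2\xi\log N\rceil,\qquad T=\omega\ell/\xi, \]
where $\omega\to\infty$ so slowly that $\omega^4\ell/N\to0$. We also use an
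auxiliary matrix $H_M$. The limit $M\to\infty$ is always taken first.

\smallskip\noindent{\bf (a)} \emph{Boxes.} A box is an interval $\Lambda$ of $\ell$
sites. Call it \emph{regular} if the entries in its rows are at most $N$ in
modulus, and the eigenvalues of the restriction $H_\Lambda$ are
$N^{-20}$-separated. By Minami's estimate, this fails with probability
$O(N^{-16})$.

Call an eigenpair $(E,\phi)$ of $H_\Lambda$ \emph{inner} if
$\|(H-E)\phi\|\le N^{-50}$, where $\phi$ is extended by zero. Let $\Xi(J)$ be the
number of inner eigenvalues in $J$. We place the boxes periodically, with gaps
of $W$ sites. The processes $\Xi$ of different boxes are then i.i.d.

The inner eigenvectors of all the boxes are orthonormal, and the matrix of
their residuals has norm at most $2\sqrt\ell N^{-50}$. Let $J$ be an interval,
and $J^+$ its $N^{-40}$-neighbourhood. By the min--max principle, the total
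number of inner eigenvalues in $J$ is at most the number of eigenvalues of
$H_M$ in $J^+$. Letting $M\to\infty$, and recalling that $\rho$ has density at
most $1$,
\begin{equation}\label{eq:up}
\EE\,\Xi(J)\le(\ell+W)\big(\rho(J)+2N^{-40}\big).
\end{equation}

\smallskip\noindent{\bf (b)} \emph{Few eigenvectors decay too fast.} Call an
eigenvector of $H_M$ \emph{steep} if at most $\ell$ of its $\theta_u$ lie in
$[-T,0)$. Call $\theta$ \emph{narrow} if at most $6\xi/\omega$ of its
coordinates lie in $[-1,1]$. This forces $\wid_{1/3}\le6\xi/\omega+1$. By Part 3
of Proposition~\ref{p:edge}, the mean number of narrow eigenvectors with
$E_i\in I$ is $o(M/\xi)$.

If $\psi$ is steep, Markov's inequality shows that $\theta+t$ is narrow for at
least half of the $t\in[0,T]$. If moreover $w\le e^{-T}$, the exponential factor
in Proposition~\ref{p:shift} is at least $1/e$ for these $t$, because
$w(\theta+r)\le e^rw(\theta)$. Integrating over $t$, we see that the mean number
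of such eigenvectors with $E_i\in I$ is at most $2e$ times the mean number of
narrow ones. The number of eigenvectors with $w>e^{-T}$ is bounded in $M$, since
$\sum_iw_i=\nu(\RR)$. So the mean number of steep eigenvectors with $E_i\in I$ is
$o(M/\xi)$.

\smallskip\noindent{\bf (c)} \emph{Good eigenvectors.} Call an eigenvector of $H_M$
\emph{good} if it is not steep, it is $K$-localised about its median, and its
median lies in a regular box, at distance at least $500K\log N$ from the ends
of that box.

For a suitable shift of the grid of boxes, the mean number of eigenvectors with
$E_i\in I$ that are not good is $o(M/\xi)$. Indeed, the first two conditions are
covered by (b) and (\ref{eq:main}). The position of the median is handled by
averaging over the shift, since $K\log N=o(\ell)$. An irregular box carries half
of the mass of at most $2\ell$ eigenvectors, so such boxes account for
$O(MN^{-16})$.

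Restricted to its box, a good eigenvector solves the eigenvalue equation for
$H_\Lambda$ up to an error $N^{-190}$. By regularity, the eigenpair is within
$N^{-160}$ of an eigenpair of $H_\Lambda$, and that eigenpair is inner. Distinct
good eigenvectors give distinct inner ones, by orthogonality.

\smallskip\noindent{\bf (d)} \emph{One box.} Fix a bounded interval $B$. Let $J$ be
the interval of energies whose unfolded image is $U+B$. With probability
$1-o(1)$ it is well defined and lies in $I$, and then $\rho(J)=|B|/N$. Condition
on such a value of $U$.

Let $Z$ be the number of good eigenvectors of a given box with $E_i\in J$. At the
site $u$ just left of the box, each of them has $e^{-T-1}\le m_u\le1/4$. We have
$\mathbf 1\{\Xi(J^+)\ge1\}\ge Z-Z(Z-1)$. Sum over the boxes, apply
Proposition~\ref{p:pair}, and let $M\to\infty$:
\[ \frac N\ell\,\PP\{\Xi(J^+)\ge1\}\ge|B|-N\epsilon(J)-\frac N\ell(T+1)^2\nu(J)^2 , \]
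where $\epsilon(J)=\liminf_MM^{-1}\EE\,\#\{i:E_i\in J,\ \psi_i\text{ not good}\}$.

By (c) and Fatou's lemma, the average of $N\epsilon(J)$ over $U$ is $o(1)$. The
average of $\nu(J)$ is $O(\xi/N)$. So with probability $1-o(1)$ we have
$\nu(J)\le\omega\xi/N$, and the last term is $O(\omega^4\ell/N)=o(1)$. Now apply
(\ref{eq:up}) to $J$ and to the two components of $J^+\setminus J$. We obtain
\begin{equation}\label{eq:grig}
\frac N\ell\,\PP\{\Xi(J)\ge1\}\to|B|,\qquad\frac N\ell\,\EE\,\Xi(J)\to|B|
\end{equation}
in probability with respect to $U$. In particular,
$\frac N\ell\PP\{\Xi(J)\ge2\}\to0$.

\smallskip\noindent{\bf (e)} \emph{The periodic matrix.} Place
$\lfloor N/(\ell+W)\rfloor\sim N/\ell$ boxes in $\ZZ/N\ZZ$. By (\ref{eq:grig})
and the Poisson limit theorem for superpositions of independent point
processes, their unfolded inner eigenvalues, seen from $U$, converge to the
Poisson process.

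With probability $1-O(N^{-16})$, the spectrum of $H^{\per}_N$ is
$N^{-20}$-separated. Then the inner eigenpairs lie within $N^{-25}$ of distinct
eigenpairs of $H_N^{\per}$. Unfolding magnifies these errors by a factor of at
most $N$. Averaging (\ref{eq:grig}) over $U$, we see that the mean number of
inner eigenvalues in $I$ is $(1+o(1))N\rho(I)$. By Proposition~\ref{p:edge},
the mean number of all the eigenvalues of $H_N^{\per}$ in $I$ has the same
asymptotics. So the unmatched eigenvalues meet $U+B$, after unfolding, with
probability $o(1)$. This proves the second claim.

Finally, by (\ref{eq:main}), all but $O(M/(A\xi))$ of the good eigenvectors with
$E_i\in I$ are $A\xi$-localised, in the mean. The boxes have the same law in
$H_M$ and in $H_N^{\per}$. By the matchings in (c) and (e), all but
$(O(1/A)+o(1))N/\xi$ of the eigenvectors of $H_N^{\per}$ with $E_i\in I$ are, in
the mean, within $o(1)$ of an $A\xi$-localised vector. This gives the upper
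bound on the width.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
Fix $W$ and a bounded interval $I$, and let $N=nW$. Let $m^{(i)}$ and
$\tilde m^{(i)}$ be the masses of $\psi_i$ on the first and on the last $W$
sites. Put $Y_i=\log(m^{(i)}/\tilde m^{(i)})$.

For $\zeta$ as in Lemma~\ref{l:green}, placed in the first block, we have
$w_i\le C_W\EE_\zeta|\langle\zeta,\psi_i\rangle|^2$. By (\ref{eq:av}), that
lemma, and dominated convergence,
\begin{equation}\label{eq:lln}
\EE\sum_{E_i\in I}w_i\,\big|Y_i/N-2\gamma_W(E_i)\big|\longrightarrow0 .
\end{equation}

Let $\chi$ be a bounded smooth function with $0\le\chi'\le1$. Under the shift of
$\theta$, the derivative of $\log m_W$ is $1-m_W$. Differentiate
Proposition~\ref{p:shift} at $t=0$, with $F=\mathbf 1_I(E)\chi(\log m_W)$. In
the term containing $w'$, apply the reflection $u\mapsto N+1-u$. We obtain
\[ \EE\sum_{E_i\in I}(1-m^{(i)})\,\chi'(\log m^{(i)})
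=\EE\sum_{E_i\in I}w_i\big[\chi(\log m^{(i)})-\chi(\log\tilde m^{(i)})\big]. \]
Let $\chi'\uparrow1$. The summands on the right are dominated by $w_i|Y_i|$.
Since $\sum_im^{(i)}=W$, the result is
\[ \EE\,\#\{i:E_i\in I\}=\EE\sum_{E_i\in I}w_iY_i+O(W). \]
Divide by $N$ and use (\ref{eq:lln}). The measures $\nu^N$ converge weakly and
have uniformly bounded densities, and $\gamma_W$ is locally bounded. Hence
$\rho(I)=2\int_I\gamma_W\,d\nu$. Together with Lemma~\ref{l:width}, this proves
(\ref{eq:exact}).

The density of $\rho$ is positive almost everywhere, hence so is $\gamma_W$.
Therefore $d\rho/\gamma_W=2\,d\nu$, and (\ref{eq:profile}) follows from Part 2
of Proposition~\ref{p:edge}.
\end{proof}

\section{Random signs and phases}\label{s:signs}

We start with a bound for the Gaussian operator, valid for every $W$.

\begin{prop}\label{p:dyn}
If $I$ is an interval and $f$ is continuous with $|f|\le\mathbf 1_I$, then
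\[ \EE\sum_{v\in\ZZ}|v|\,|f(H)_{0v}|^2\le2\pi\nu(I). \]
\end{prop}

\begin{proof}
The matrices $P_uf(H_N)(1-P_u)$ and $(1-P_u)f(H_N)P_u$ are contractions. So
their squared Hilbert--Schmidt norms are at most their trace norms. These are
at most
\[ \sum_{E_i\in I}\|P_u\psi_i\|\,\|(1-P_u)\psi_i\|
=\sum_{E_i\in I}\frac1{2\cosh(\theta_u(\psi_i)/2)} . \]
By Corollary~\ref{c:key}, the expectation of this sum is at most $\pi\nu^N(I)$.
Summing over $u$ gives
$\EE\sum_{u,v}|u-v|\,|f(H_N)_{uv}|^2\le2\pi N\nu^N(I)$. Divide by $N$, let
$N\to\infty$, and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dyn}]
With $H$ in place of $H_N^\flat$, the claim follows from
Proposition~\ref{p:dyn}, Markov's inequality, and
$\nu(I(\lambda))\to\frac\beta2S_\beta(\lambda)$. It remains to compare the two
ensembles.

Let $n,n'\asymp W^{4/5}$. Consider
$\EE(\widehat H^n)_{0v}(\widehat H^{n'})_{v0}$ as a function of
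$v\in\ZZ/N\ZZ$, for each of $H$, $H_N^\flat$ and $H_N^{\per}$. For $H$, we sum
over the residue class of $v$. The three functions vanish if $n+n'$ is odd.
Otherwise they are non-negative, and the third dominates the other two
pointwise. By Part 3 of Lemma~\ref{l:mom}, their sums over $v$ agree up to
$o(W^{-6/5})$. Hence the functions agree up to $o(W^{-6/5})$ in $\ell^1$.

This gives the comparison for any fixed linear combination of the polynomials
\[ e_t(E)=\tfrac12\big(\widehat E^{2n}+\widehat E^{2n+1}\big),\qquad
n=\lfloor tW^{4/5}\rfloor,\quad t>0. \]
They converge to $e^{-ty}$ at the right edge and to zero at the left edge. The
functions $e^{-ty}$ span a dense subspace of $L^2(\sigma_\beta)$, by the
uniqueness theorem for Laplace transforms. Choose a combination
$\sum_la_le^{-t_ly}$ within $\varepsilon$ of $\varphi$ in this space, and set
\[ r(E)=\varphi\big(2W^{4/5}(1-\widehat E)\big)-\sum_la_le_{t_l}(E). \]
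The mean spectral measures and their Laplace transforms converge, by
Section~\ref{s:edge}. So
\[ W^{6/5}\,\EE\sum_v|r(H)_{0v}|^2=W^{6/5}\,\EE\big(|r|^2(H)\big)_{00}
\le\varepsilon^2+o(1), \]
and the same holds for $H_N^\flat$. Apply the triangle inequality and let
$\varepsilon\to0$.
\end{proof}

\section{Concluding remarks}\label{s:cr}

\noindent{\bf I.} Theorems~\ref{th:loc} and~\ref{th:P} describe all but a small
proportion of the eigenvectors in a window. They do not give the length of a
prescribed eigenvector, such as the top one. Likewise, (\ref{eq:profile}) and
the Poisson limit are averaged over the energy. Versions at a fixed energy
would need regularity of $\rho_W$ below the scale of the edge window.

\medskip\noindent{\bf II.} The factor $\log N$ in Theorem~\ref{th:P} comes from the
crude matching of eigenvectors with those of the boxes. We expect that
$N\gg W^{6/5}$ suffices.

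\medskip\noindent{\bf III.} Inserting the semicircle law into (\ref{eq:exact}) gives
the length $\beta W^2(4-x^2)/6$ at the energy $x\sqrt q$, after averaging over
$x$. This has the form predicted in \cite{FM}. At the edge, it is conjectured
in \cite{FLD,F} that $\sigma_\beta$ is given by a solution of the first
Painlev\'e equation. That would make (\ref{eq:profile}) explicit.

\medskip\noindent{\bf IV.} Lemma~\ref{l:liou} uses that the Gaussian density is a
function of the spectrum, and that conjugation by triangular matrices respects
the band. For random signs and phases we have proved only
Theorem~\ref{th:dyn}, in which $W\to\infty$ before the time does. We have not
proved localisation of their individual eigenvectors on the scale $W^{6/5}$.
Nor do we know a substitute for the flow in higher dimensions.

\end{document}
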